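\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Def}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textbf{Solving the Multiplicative Horn Problem in Polynomial Time\\ by Gradient Regularization}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

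\begin{abstract}
We study the multiplicative Horn problem: given $m$ spectra on the unit circle, find unitary $n\times n$ matrices with these spectra whose product is the identity, or decide that there are none. The feasible spectra are described by exponentially many inequalities from quantum Schubert calculus. To our knowledge, no polynomial-time algorithm was available, even for the decision problem with $m=3$. In this paper, we give a deterministic algorithm that decides feasibility exactly in time polynomial in the binary length of the input. It also constructs the matrices to accuracy $\varepsilon$ in time polynomial in that length and in $\ln\frac1\varepsilon$. The main step is a Newton step regularized by the first power of the residual, as in the minimization of Quasi-Self-Concordant functions. We prove that this step can be slow only near a reducible tuple, where a direction of substantial negative curvature is available whenever the problem is feasible. Multiple eigenvalues and boundary instances are allowed. As a consequence, non-vanishing of the $\mathfrak{sl}_n$ fusion coefficients, with weights and level written in binary, is decidable in polynomial time.
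\end{abstract}

\section{Introduction}

\subsection{Motivation.}

How are the eigenvalues of a sum or a product of matrices related to the eigenvalues of the terms? For Hermitian sums and unitary products, the possible spectra have been completely characterized. Two computational tasks remain after such a characterization: to \textit{decide} whether given spectra can occur, and to \textit{construct} the matrices.

\paragraph{Sums of Hermitian Matrices.}
The classical Horn problem concerns the equation $A_1+\dots+A_m=0$ for Hermitian matrices with prescribed eigenvalues. It was solved in \cite{klyachko,kt}; see \cite{mpw} for a recent treatment. The honeycombs of \cite{kt} express feasibility by a linear program of polynomial size, which yields a polynomial-time test for positivity of the Littlewood--Richardson coefficients \cite{dm,mns}. The matrices can be found by randomized scaling algorithms in time polynomial in $1/\varepsilon$ \cite{franks,bfg}. These algorithms minimize a geodesically convex potential on a matrix group. Their second-order versions are analysed through the distance to an approximate minimizer, which is exponential for some group actions \cite{fr}.

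\paragraph{Products of Unitary Matrices.}
In the \textit{multiplicative} Horn problem, we are given conjugacy classes $C_1,\dots,C_m$ of $SU(n)$, and we look for a solution of
\begin{equation}\label{Main}
U_1U_2\cdots U_m=I,\qquad U_j\in C_j .
\end{equation}
For $m=3$, this asks for unitary $U$ and $V$ such that $U$, $V$ and $UV$ have prescribed spectra. The problem governs the unitary local systems on a punctured sphere and the non-vanishing of conformal blocks \cite{aw,bel01,bel08}. It also arises in the synthesis of quantum circuits \cite{pcs}.

The feasible classes form a convex polytope \cite{mw}, described by exponentially many inequalities indexed by Gromov--Witten invariants of Grassmannians \cite{aw,bel01}. These inequalities can be generated recursively \cite{bel08}. However, no analogue of the honeycomb linear program seems to be known: the positive formula of \cite{ft} involves a large family of polytopes. One can combine the saturation theorem of \cite{bel08}, the reduction to two-step flag varieties \cite{bkt}, and the randomized vanishing test of \cite{pr}. This takes time polynomial in the common \textit{denominator} of the angles, which is exponential in their length, and it produces no matrices. We know of no earlier polynomial-time algorithm, deterministic or randomized, for either task.

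\paragraph{Gradient Regularization.}
Our starting point is the work of Doikov \cite{doikov} on Quasi-Self-Concordant functions. For these functions and for steps of bounded length, the error of linearizing the gradient is at most a constant $M$ times the square of the \textit{local} norm of the step. It was shown in \cite{doikov} that adding $M\|\nabla f\|$ times the identity to the Hessian compensates for this error, however degenerate the Hessian is. Regularization by a power of the gradient or residual norm appeared earlier in \cite{fy,polyak,mishchenko}. We use the combination of the first power with an error bound in the local norm, and we apply it to the non-convex equation~\eqref{Main}.

\subsection{Contributions.}

We equip each conjugacy class with a local norm whose weights are the distances between its eigenvalues. In this norm, the product map satisfies an error bound of the Quasi-Self-Concordant type with $M=\cO(n+m)$. This constant does not depend on the eigenvalue gaps (Section~\ref{SecNorms}). It leads to the step
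$$
\boxed{\;w=-J^*\bigl(JJ^*+2M\,\|U_1\cdots U_m-I\|\bigr)^{-1}G,\;}
$$
where $J$ is the Jacobian of the product and $G$ is the skew-Hermitian part of the product. In Section~\ref{SecNewton}, we show that either this step contracts the residual, or it reveals a block-diagonal tuple with almost the same residual.

In Section~\ref{SecReducible}, we study a Hermitian form attached to a block-diagonal tuple. Its non-zero eigenvalues are at least $\frac1{2m+3}$ in absolute value, and one of them is negative if \eqref{Main} is solvable. This gives a step that escapes from such a tuple (Section~\ref{SecEscape}).

In Section~\ref{SecPath}, we put both steps into a path-following scheme with an explicit initial point. For every feasible instance, it finds $U_j\in C_j$ with $\|U_1\cdots U_m-I\|\le\varepsilon$ in
\begin{equation}\label{Complexity}
\cO\Bigl((n+m)^{34}\ln\frac{n+m}{\varepsilon}\Bigr)
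\end{equation}
steps (Theorem~\ref{ThMain}). We have not tried to optimize the exponent. The method is deterministic and runs in polynomial time on a Turing machine. Hence, feasibility of \eqref{Main} belongs to $\mathsf P$ (Theorem~\ref{ThBits}), and so does non-vanishing of the fusion coefficients (Corollary~\ref{CorFusion}).

\subsection{Notation.}

We assume that $n\ge2$ and $m\ge3$, the other cases being trivial, and fix
$$
M\Def200(n+m)\ge1000,\qquad \tau\Def M^{-30}.
$$
For $A,B\in\C^{n\times n}$, let $(A,B)\Def\tr A^*B$ and $\la A,B\ra\Def\re(A,B)$. We denote by $\|\cdot\|$ the Frobenius norm, also for tuples of matrices, and by $\fu$ the space of skew-Hermitian matrices. We write $\hat A\Def A-A^*\in\fu$.

For a unitary $S$, we use two operators on $\C^{n\times n}$:
$$
T_SX\Def SXS^*,\qquad D_S\Def|1-T_S| .
$$
In an orthonormal eigenbasis of $S$ with eigenvalues $\lambda_a$, the operator $D_S$ multiplies the entry $X_{ab}$ by $d_{ab}\Def|\lambda_a-\lambda_b|\le2$. Both operators commute with $X\mapsto X^*$.

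The conjugacy classes of $SU(n)$ correspond bijectively to the points of the \textit{alcove}
$$
\fA\Def\Bigl\{x\in\mathbb R^n:\ x_1\ge\dots\ge x_n\ge x_1-1,\ \ \textstyle\sum_a x_a=0\Bigr\}.
$$
The class $C(x)$ has eigenvalues $e^{2\pi\ii x_a}$. The induced map $SU(n)\to\fA$ is $\frac1{2\pi}$-Lipschitz for the Riemannian distance defined by $\|\cdot\|$.

Our input is $\alpha=(\alpha_1,\dots,\alpha_m)\in\fA^m$, and $\cP$ is the set of those $\alpha$ for which \eqref{Main} is solvable with $C_j=C(\alpha_j)$. The problem for $U(n)$ reduces to this one by checking the determinants and multiplying the classes by scalars. For fixed classes, let
$$
\cM\Def C_1\times\dots\times C_m,\qquad \Phi(U)\Def U_1\cdots U_m,\qquad g(U)\Def\|\Phi(U)-I\| .
$$
Our analysis relies on two known theorems.
\begin{itemize}
\item[\textbf{(A)}] \cite{aw,bel01} The set $\cP$ is cut out of $\fA^m$ by finitely many inequalities of the form $\sum_j\sum_{a\in I_j}\alpha_{j,a}\le d$, with $I_j\subseteq\{1,\dots,n\}$ and $d\in\mathbb Z$. In particular, it is convex.
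\item[\textbf{(B)}] \cite{amm,mw} For any classes $C_j$ of $SU(n)$, the fibres of $\Phi:\cM\to SU(n)$ are connected, and the set $\{x\in\fA: C(x)\subseteq\Phi(\cM)\}$ is convex.
\end{itemize}
The second one is the convexity theorem for group-valued moment maps, applied to a product of conjugacy classes.

\section{Local Norms on Conjugacy Classes}\label{SecNorms}

Until Section~\ref{SecPath}, the classes are fixed, and we assume that the $n$ eigenvalues of each class are at pairwise distances at least $\gamma\in(0,1]$. The value of $\gamma$ determines the size of the region where our steps work, but it does not affect their rate.

Let $S$ belong to one of these classes. Consider the open set of matrices $N$ that have exactly one eigenvalue, counted with multiplicity, in each disc $|z-\lambda_a|<\gamma/2$. Denote the corresponding spectral projectors by $E_a(N)$, and set
$$
\Pi_S(N)\Def\textstyle\sum_a\lambda_aE_a(N).
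$$
This map is holomorphic, and it sends unitary matrices to the class of $S$. Any matrix commuting with $N$ also commutes with $\Pi_S(N)$. The following estimate is in the spirit of the quadratic residual bounds for eigenvalues \cite{mathias}.

\begin{lemma}\label{LemSpectral}
Let $N=S+E$. Assume that, in an orthonormal eigenbasis of $S$,
$$
|E_{ab}|\le\sqrt{d_{ab}}\,x_{ab}+y_{ab},\qquad\text{where}\quad\|x\|^2\le\rho,\quad\|y\|\le\rho,\quad36\rho<\gamma .
$$
Then $\Pi_S(N)$ is defined, and $\|\Pi_S(N)-N\|\le36n\rho$.
\end{lemma}
\begin{proof}
We may assume that $\rho>0$. Let $z$ lie on a circle of radius $r=18\rho<\gamma/2$ around an eigenvalue of $S$. Then $|z-\lambda_a|\ge r$ for all $a$. The larger of $|z-\lambda_a|$ and $|z-\lambda_b|$ is at least $d_{ab}/2$, so their product is at least $\max\{r^2,rd_{ab}/2\}$. For a diagonal $L$ with $L^2=(zI-S)^{-1}$, we get
$$
\|LEL\|\le\sqrt{2\rho/r}+\rho/r=\tfrac13+\tfrac1{18}<\tfrac12 .
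$$
Therefore, $zI-S-tE=L^{-1}(I-tLEL)L^{-1}$ is invertible for all $t\in[0,1]$, and its inverse has operator norm at most $2/r$. By continuity in $t$, each circle encloses exactly one eigenvalue $\lambda_a'$ of $N$. By the Cauchy formula, the rank-one projector $E_a(N)$ has norm at most $2$. Thus,
$\|\Pi_S(N)-N\|=\|\sum_a(\lambda_a-\lambda_a')E_a(N)\|\le2nr$.
\end{proof}

Let us introduce coordinates around a point $U\in\cM$. Denote $\Phi_0=I$, $\Phi_j=U_1\cdots U_j$, $\Phi=\Phi_m$, and
$$
S_j\Def\Phi_{j-1}U_j\Phi_{j-1}^{-1}\in C_j,\qquad T_j\Def T_{S_j},\qquad D_j\Def D_{S_j}.
$$
Then $\Phi_j=S_j\cdots S_1$, so $U\mapsto(S_1,\dots,S_m)$ is a bijection of $\cM$. For a small tuple of matrices $w=(w_1,\dots,w_m)$, we define
$$
K_j(w)\Def\Pi_{S_j}\bigl(\exp(D_j^{1/2}w_j)S_j\bigr)S_j^{-1},\qquad
K(w)\Def K_1(w)\cdots K_m(w),\qquad
Jw\Def\sum_{j=1}^mD_j^{1/2}w_j .
$$
For $w\in\fu^m$, the \textit{step} from $U$ along $w$ is the point $U(w)\in\cM$ with components
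$$
\boxed{\;U_j(w)\Def\Phi_{j-1}^{-1}K_j(w)\Phi_j=\Phi_{j-1}^{-1}\bigl(K_j(w)S_j\bigr)\Phi_{j-1}.\;}
$$
The product of these matrices telescopes, which gives
\begin{equation}\label{NewResidual}
\Phi(U(w))=K(w)\Phi,\qquad g(U(w))=\|R+K(w)-I\|,\qquad R\Def I-\Phi^* .
\end{equation}
Note that $\|R\|=g(U)$. The next lemma is our counterpart of the bound on the variation of the gradient in \cite{doikov}.

\begin{lemma}\label{LemQSC}
The map $K$ is holomorphic near the complex ball $\|w\|\le\sqrt\gamma/M$, and on this ball
\begin{equation}\label{QSC}
\boxed{\;\|K(w)-I-Jw\|\le M\|w\|^2.\;}
\end{equation}
The quadratic term $Q(w)$ of its Taylor series satisfies $\|Q(w)\|\le M\|w\|^2$. For $\|w\|=1$ and $0\le t\le\sqrt\gamma/(2M)$, we have
\begin{equation}\label{Taylor}
\|K(tw)-I-tJw-t^2Q(w)\|\le2M^2t^3/\sqrt\gamma .
\end{equation}
\end{lemma}
\begin{proof}
Let $\delta=D_j^{1/2}w_j$, so that $\|\delta\|^2\le2\|w_j\|^2\le1$. In the eigenbasis of $S_j$, we have $|(\delta S_j)_{ab}|=\sqrt{d_{ab}}\,|(w_j)_{ab}|$. Also, $\|e^\delta-I-\delta\|\le\|\delta\|^2$. Hence, Lemma~\ref{LemSpectral} applies to $e^\delta S_j$ with $\rho=2\|w_j\|^2$, and we obtain
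$$
\|K_j(w)-I-\delta\|\le(72n+2)\|w_j\|^2\le73n\|w_j\|^2,\qquad\|K_j(w)-I\|\le2\|w_j\| .
$$
Thus, $x\Def\sum_j\|K_j(w)-I\|\le2\sqrt m\|w\|\le1$. Expand $K(w)$ in the differences $K_j(w)-I$. The terms of degree at least two have total norm at most $e^x-1-x\le x^2$. This proves \eqref{QSC} with the constant $73n+4m\le M$.

Let $r=\sqrt\gamma/M$ and $\|w\|=1$. By the Cauchy estimates, the coefficient of $t^k$ in $K(tw)$ has norm at most $Mr^{2-k}$ for $k\ge2$. Taking $k=2$, and then summing over $k\ge3$, gives the other two claims.
\end{proof}

We denote by $G\Def\frac12(\Phi-\Phi^*)$ the skew-Hermitian part of $R$. Suppose that $g(U)\le2/M$. Then the eigenvalues of $\Phi$ are $e^{\ii\theta_a}$ with $\theta_1\ge\dots\ge\theta_n$ and $\|\theta\|\le\pi/M$. Since $\det\Phi=1$ and $|\sin\theta_a|=|e^{\ii\theta_a}-1|\cos\frac{\theta_a}2$, we have
\begin{equation}\label{Angles}
\textstyle\sum_a\theta_a=0,\qquad\frac1{2\pi}\theta\in\fA,\qquad\|G\|\ge0.99\,g(U).
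\end{equation}
The eigenvalues of $-\ii G$ are $\sin\theta_a$, in the same order.

\section{Newton Step with Gradient Regularization}\label{SecNewton}

Let $g=g(U)$, and let $H\Def JJ^*=\sum_{j=1}^mD_j$. This is a positive semidefinite operator on $\fu$, and we assume nothing about its small eigenvalues. Consider the step
\begin{equation}\label{Newton}
\boxed{\;\beta:=2Mg,\qquad X:=(H+\beta)^{-1}G,\qquad U^+:=U(-J^*X).\;}
\end{equation}

\begin{theorem}\label{ThNewton}
Let $0<g\le\gamma/M$. Then step \eqref{Newton} is well defined, and
\begin{equation}\label{Progress}
g(U^+)\le g-M\la HX,X\ra-\frac{\|HX\|^2}{2g}.
\end{equation}
\end{theorem}
\begin{proof}
For $w=-J^*X$, we have $Jw=-HX\in\fu$ and $\|w\|^2=\la HX,X\ra$. Since $G=HX+\beta X$,
$$
\|R+Jw\|^2=g^2-2\la G,HX\ra+\|HX\|^2=g^2-2\beta\|w\|^2-\|HX\|^2 .
$$
The left hand side is non-negative, so $\|w\|^2\le g/(4M)\le\gamma/M^2$, and Lemma~\ref{LemQSC} applies. Using \eqref{NewResidual}, \eqref{QSC} and $\sqrt{g^2-x}\le g-x/(2g)$, we get
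$$
g(U^+)\le g-\frac\beta g\|w\|^2-\frac{\|HX\|^2}{2g}+M\|w\|^2 .
$$
By our choice of $\beta$, this is \eqref{Progress}.
\end{proof}

We say that the step \textit{stalls} if $g(U^+)>(1-\tau)g$. In this case, \eqref{Progress} gives
\begin{equation}\label{Stall}
\la H(\beta X),\beta X\ra\le4M\tau g^3,\qquad\|G-\beta X\|\le\sqrt{2\tau}\,g .
\end{equation}
Thus, $\beta X$ is close to $G$ and almost commutes with all $S_j$. Let us make this commutation exact.

Set $\Delta\Def M^{-7}g$. Sort the eigenvalues of $-\ii\beta X$ in decreasing order and divide them into consecutive clusters. We require that neighbours in one cluster differ by at most $2\Delta$, and that neighbours in different clusters differ by at least $\Delta$. Let $P_p$ be the spectral projector of the $p$th cluster, and let $y_p$ be one of the eigenvalues in this cluster. Denote
$$
Y\Def\ii\sum_py_pP_p,\qquad\cB(A)\Def\sum_pP_pAP_p .
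$$
Let $N_j$ be the unitary polar factor of $\cB(S_j)$, and put $\bar S_j\Def\Pi_{S_j}(N_j)$. We call the point $\bar U\in\cM$ that corresponds to $(\bar S_1,\dots,\bar S_m)$ the \textit{splitting} of $U$. We write $\bar\Phi,\bar G,\bar g$ for the values of $\Phi,G,g$ at $\bar U$.

\begin{lemma}\label{LemSplit}
Let $0<g\le\gamma/M$, and let step \eqref{Newton} stall. Then $\bar U$ is well defined, its components commute with all $P_p$, and
\begin{equation}\label{Split}
0.9\,g\le\|\bar G\|\le\bar g\le\bigl(1+\tfrac1{100}M^{-13}\bigr)g,\qquad\|\bar G-Y\|\le M^{-5}g .
\end{equation}
Moreover, there is an index $k$ with $\Gamma\Def y_k-y_{k+1}\ge1000M^{-2}g$. For $P\Def P_1+\dots+P_k$, the eigenvalues of $-\ii\bar G$ on the range of $P$ exceed those on its kernel by at least $\Gamma/2$.
\end{lemma}
\begin{proof}
First, we bound the local norms of the projectors. The Fourier series of $|\sin|$ gives $|1-z|=\sum_{l\ge1}c_l|1-z^l|^2$ for $|z|=1$, where $c_l=\frac4{\pi(4l^2-1)}>0$. Hence, for any matrix $A$,
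$$
\la D_jA,A\ra=\textstyle\sum_{l\ge1}c_l\|[S_j^l,A]\|^2 .
$$
Computing in an eigenbasis of $X$, we have, for any matrix $B$,
$$
\textstyle\sum_p\|[B,P_p]\|^2=2\sum_{p\ne p'}\|P_pBP_{p'}\|^2\le2\Delta^{-2}\|[B,\beta X]\|^2 .
$$
Denote $\nu_j\Def\sum_p\la D_jP_p,P_p\ra$ and $\nu\Def\sum_j\nu_j$. By \eqref{Stall},
\begin{equation}\label{Nu}
\nu\le2\Delta^{-2}\cdot4M\tau g^3=8M^{-15}g .
\end{equation}

Next, we show that the blocks of $S_j$ have almost the correct spectrum. Let $A_j=\cB(S_j)$ and $F_j=A_j-S_j=\sum_pP_p[S_j,P_p]$. Since $d_{ab}\le2$, we have $\|F_j\|^2=\frac12\sum_p\|[S_j,P_p]\|^2\le\nu_j$. In the eigenbasis of $S_j$,
$$
(F_j)_{ab}=\textstyle\sum_{p,c}(P_p)_{ac}(\lambda_c-\lambda_b)(P_p)_{cb}.
$$
Put $\omega_b=\sum_{p,c}d_{cb}|(P_p)_{cb}|^2$, so that $\sum_b\omega_b=\nu_j$. Note that $d_{cb}\le\sqrt{d_{cb}}(\sqrt{d_{ab}}+\sqrt{d_{ac}})$ and $\sum_{p,c}|(P_p)_{ac}|^2=1$. By the Cauchy--Schwarz inequality,
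$$
|(F_j)_{ab}|\le\sqrt{d_{ab}\,\omega_b}+\sqrt{\omega_a\omega_b}.
$$
Applying $\cB$ to $S_j^*S_j=I$ gives $I-A_j^*A_j=\cB(F_j^*F_j)$. Thus, $A_j$ is invertible, $N_j$ commutes with all $P_p$, and $\|N_j-A_j\|\le\|I-A_j^*A_j\|\le\nu_j$. Therefore, Lemma~\ref{LemSpectral} applies to $N_j$, with $\|x\|^2=n\nu_j$, $\|y\|\le2\nu_j$ and $\rho=n\nu_j$. We conclude that $\bar S_j\in C_j$ is defined, commutes with all $P_p$, and satisfies
$$
\|\bar S_j-A_j\|\le37n^2\nu_j .
$$

Now we compare the products. Expand $\Phi=(A_m-F_m)\cdots(A_1-F_1)$, where each $A_j$ has operator norm at most $1$. The terms with exactly one factor $F_j$ are annihilated by $\cB$. The terms with two or more such factors have total norm at most $(\sum_j\|F_j\|)^2\le m\nu$. Hence,
$$
\|\bar\Phi-\cB(\Phi)\|\le(37n^2+m)\nu\le\tfrac1{1000}M^2\nu\overset{\eqref{Nu}}\le\tfrac1{100}M^{-13}g .
$$
Since $\cB$ is an orthogonal projection that fixes $I$, this gives the upper bound on $\bar g$. By \eqref{Stall} and the choice of clusters,
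$$
\|G-Y\|\le\sqrt{2\tau}\,g+2n^{3/2}\Delta\le\tfrac12M^{-5}g .
$$
As $\cB(Y)=Y$, we get $\|\bar G-Y\|\le M^{-5}g$. Together with \eqref{Angles}, this gives $\|\bar G\|\ge0.9g$.

Finally, by \eqref{Angles} at $\bar U$, the matrix $-\ii\bar G$ has eigenvalues of both signs. So its extreme eigenvalues differ by at least $0.9g/\sqrt n$. By Weyl's inequality, those of $-\ii Y$ differ by at least $g/(2\sqrt n)$. Thus, for some $k$ we have $y_k-y_{k+1}\ge g/(2n^{3/2})\ge1000M^{-2}g$. The last claim holds because $\bar G$ commutes with $P$ and $\|\bar G-Y\|\le\Gamma/4$.
\end{proof}

\section{Curvature at Reducible Points}\label{SecReducible}

In this section, $U\in\cM$ is any point with $g(U)\le2/M$ and with the following property: for some $r$ we have $\theta_r>\theta_{r+1}$, and all $U_j$ commute with the spectral projector $P$ of $\Phi$ for the angles $\theta_1,\dots,\theta_r$. By Lemma~\ref{LemSplit}, the splitting is such a point.

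Set $\ell=m+1$ and $S_\ell=\Phi^{-1}$, with the corresponding operators $T_\ell$ and $D_\ell$. Then $T_\ell\cdots T_1=1$. All $T_j$ preserve the space of off-diagonal blocks
$$
\W\Def\{A\in\C^{n\times n}:\ A=PA(I-P)\}.
$$
Each $1-T_j$ is invertible on $\W$, since $S_j$ has no eigenvalue common to the range and the kernel of $P$. For $\xi\in\W^\ell$, denote
$$
\delta_j\Def(1-T_j)\xi_j,\qquad\sigma_j\Def\delta_1+\dots+\delta_j,\qquad\sigma_0\Def0 .
$$
On the complex vector space $\cZ\Def\{\xi\in\W^\ell:\sigma_\ell=0\}$, we consider an inner product and a sesquilinear form:
$$
(\xi,\xi')_U\Def\sum_{j=1}^\ell(\xi_j,D_j\xi_j')=\sum_{j=1}^\ell(D_j^{-1}\delta_j,\delta_j'),\qquad
\Omega(\xi,\xi')\Def\sum_{j=1}^\ell(\xi_j+\sigma_{j-1},\delta_j').
$$
The first formula also defines a norm $\|\cdot\|_U$ on all of $\W^\ell$. The form $\Omega$ is the classical cup product of parabolic cocycles \cite{goldman,ghjw}. Since $\re(\xi_j,\delta_j)=\frac12\|\delta_j\|^2$, we have $\re\Omega(\xi,\xi)=\frac12\|\sigma_\ell\|^2=0$. Therefore, $-\ii\Omega$ is Hermitian on $\cZ$. We write
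$$
h(\xi)\Def\im\Omega(\xi,\xi),
$$
and take the eigenvalues of this form with respect to $(\cdot,\cdot)_U$. They are separated from zero by a constant that depends only on $m$.

\begin{lemma}\label{LemGap}
The kernel of $h$ consists of the vectors $b$ with $b_j=T_{j-1}\cdots T_1c$ for some $c\in\W$. Every non-zero eigenvalue $\mu$ of $h$ satisfies
$$
\boxed{\;|\mu|\ge\frac1{2m+3}.\;}
$$
\end{lemma}
\begin{proof}
For a vector $b$ of this form, we have $\sigma_{j-1}=c-b_j$ and $\sigma_\ell=0$. Hence, $b\in\cZ$, and $\Omega(b,\xi')=(c,\sum_j\delta_j')=0$ for all $\xi'\in\cZ$.

Let $\xi$ be an eigenvector with eigenvalue $\mu$ and $\|\xi\|_U=1$. This means that
$$
\textstyle\sum_j(\xi_j+\sigma_{j-1}+\ii\mu D_j^{-1}\delta_j,\ \delta_j')=0\qquad\text{whenever }\delta'\in\W^\ell\text{ and }\sum_j\delta_j'=0 .
$$
So the first arguments are all equal to some $c\in\W$. Let $b$ be the kernel vector defined by this $c$, and put $c_j=c-\sigma_{j-1}$. Then $c_1=b_1$, and
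$$
\xi_j=c_j-\ii\mu D_j^{-1}\delta_j,\qquad
c_{j+1}=c_j-(1-T_j)\xi_j=T_jc_j+\ii\mu(1-T_j)D_j^{-1}\delta_j .
$$
The operators $T_j$ and $(1-T_j)D_j^{-1}$ are unitary on $\W$. Using $D_j\preceq2$, we obtain
$$
\|c_j-b_j\|\le|\mu|\textstyle\sum_k\|\delta_k\|\le|\mu|\sqrt{2\ell},
$$
and consequently,
$$
\|\xi-b\|_U\le\sqrt{2\ell}\,\max_j\|c_j-b_j\|+|\mu|\le(2\ell+1)|\mu| .
$$
If $\mu=0$, then $\xi=b$. Otherwise, $\xi$ is orthogonal to $b$, and the left hand side is at least $1$.
\end{proof}

Let us relate $h$ to the second derivative of the product.

\begin{lemma}\label{LemSecond}
Let $\xi\in\cZ$. For $1\le j\le\ell$, let $S_j(t)$ be a smooth curve in the conjugacy class of $S_j$, with $S_j(0)=S_j$ and $S_j'(0)=[\hat\xi_j,S_j]$. Then
$$
\Psi(t)\Def\bigl(S_1(t)S_1^{-1}\bigr)\cdots\bigl(S_\ell(t)S_\ell^{-1}\bigr)=I+t^2\Psi_2+\cO(t^3),\qquad\Psi_2\in\fu .
$$
If $Y\in\fu$ commutes with all $S_j$, and $[Y,\xi_j]=\ii\kappa\xi_j$ for all $j$ and some real $\kappa$, then $\la Y,\Psi_2\ra=\kappa h(\xi)$.
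\end{lemma}
\begin{proof}
The map $\zeta\mapsto e^\zeta S_je^{-\zeta}$ from $\fu$ to the class is a submersion at $0$. Hence, we can write $S_j(t)S_j^{-1}=e^{\zeta_j(t)}e^{-T_j\zeta_j(t)}$, where $\zeta_j(t)=t\hat\xi_j+t^2\eta_j+\cO(t^3)$. By the Baker--Campbell--Hausdorff formula, the linear term of $\log\Psi(t)$ is $\hat\sigma_\ell=0$, and its quadratic term is
$$
\Psi_2=\textstyle\sum_j(1-T_j)\eta_j+\frac12\sum_j[\hat\xi_j+\hat\sigma_{j-1},\hat\delta_j].
$$
The first sum is orthogonal to $Y$. For $A=\xi_j+\sigma_{j-1}$, we have $[Y,A]=\ii\kappa A$. Thus,
$$
\la Y,[\hat A,\hat\delta_j]\ra=\la[Y,\hat A],\hat\delta_j\ra=2\re(\ii\kappa A,\delta_j)=2\kappa\im(A,\delta_j).
$$
Summing over $j$ gives the claim.
\end{proof}

The next lemma is where solvability of the problem enters. It follows the local-to-global reasoning that is familiar for moment maps \cite{atiyah,kirwan}.

\begin{lemma}\label{LemNegative}
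If $I\in\Phi(\cM)$, then $h$ has a negative eigenvalue.
\end{lemma}
\begin{proof}
We keep writing $\Phi$ for $\Phi(U)$. Let $\cF=\{V\in\cM:\Phi(V)=\Phi\}$, and let $\cF_P\subseteq\cF$ be the closed set of tuples commuting with $P$. Each $V\in\cF_P$ has its own space $\cZ_V$ and form $h_V$. The space $\cZ_V$ is a graph over $(\xi_1,\dots,\xi_m)\in\W^m$, so the eigenvalues of $h_V$ are continuous in $V$. By Lemma~\ref{LemGap}, the set
$$
\cF_+\Def\{V\in\cF_P:\ h_V\ge0\}
$$
is open and closed in $\cF_P$. Assume, for contradiction, that $U\in\cF_+$.

For a unitary $A$ near $\Phi$, let $f(A)$ be the sum of its $r$ largest angles, and let $P(A)$ be the corresponding spectral projector. We claim that each $V\in\cF_+$ has a neighbourhood in $\cM$ on which
\begin{equation}\label{Claim}
f(\Phi(V'))\ge f(\Phi),\quad\text{with equality only if $V'$ commutes with $P(\Phi(V'))$.}
\end{equation}

Suppose that \eqref{Claim} fails along a sequence $V^k\to V$. After conjugating $V^k$ by unitaries tending to $I$, we may assume that $P(\Phi(V^k))=P$. Each $V_j^k$ is conjugate to $V_j$ by a unitary tending to $I$. By the inverse function theorem, such a unitary factors as $e^{\hat\eta}u$, where $\eta\in\W$ tends to $0$, and $u$ commutes with $P$ and tends to $I$. Put $W_j^k=uV_ju^{-1}$. Then $W^k\to V$, and telescoping as in \eqref{NewResidual} gives
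$$
\Phi(V^k)=\Xi(W^k,\xi^k)\,\Phi(W^k),\qquad
\Xi(W,\xi)\Def\prod_{j=1}^me^{\hat\xi_j}S_j(W)e^{-\hat\xi_j}S_j(W)^{-1},
$$
for some $\xi^k\in\W^m$ tending to $0$. Here, $S_j(W)$ denotes the matrix $S_j$ of the tuple $W$.

Consider the smooth maps
$$
\psi\Def P\,\Xi\,(I-P),\qquad\varphi\Def\arg\det\bigl(P\,\Xi P|_{\operatorname{range}P}\bigr).
$$
Both vanish at $\xi=0$. Conjugation by $2P-I$ shows that $\varphi$ is even in $\xi$. The matrices $\Phi(V^k)$ and $\Phi(W^k)$ commute with $P$, and $\Phi(W^k)$ has the same determinant on the range of $P$ as $\Phi$. Hence, for large $k$,
$$
\psi(W^k,\xi^k)=0,\qquad\varphi(W^k,\xi^k)=f(\Phi(V^k))-f(\Phi)\le0 .
$$
We have $\xi^k\ne0$, since otherwise \eqref{Claim} would hold at $V^k$. Passing to a subsequence, let $\xi^k/\|\xi^k\|\to\xi\ne0$. Dividing the first relation by $\|\xi^k\|$ and taking the limit gives $\sigma_m=0$ at $V$. Thus, $(\xi,0)\in\cZ_V$. By Lemma~\ref{LemSecond} with $Y=\ii P$ and $\kappa=1$,
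$$
\varphi(V,t\xi)=t^2\im\tr(P\Psi_2)+\cO(t^3)=t^2h_V\bigl((\xi,0)\bigr)+\cO(t^3).
$$
Dividing the second relation by $\|\xi^k\|^2$, we therefore get $h_V((\xi,0))\le0$. Since $h_V\ge0$, the vector $(\xi,0)$ lies in the kernel. By Lemma~\ref{LemGap}, a kernel vector with a zero component is zero. This contradiction proves \eqref{Claim}.

By \eqref{Claim}, all points of $\cF$ near $\cF_+$ belong to $\cF_P$. So $\cF_+$ is open and closed in $\cF$, and (B) gives $\cF_+=\cF$. Thus, the inequality in \eqref{Claim} holds on an open set containing $\cF$. Since $\cM$ is compact, this set contains the fibres over all points close to $\Phi$.

On the other hand, by \eqref{Angles}, the convexity in (B), and $I\in\Phi(\cM)$, the matrix $\exp(t\log\Phi)$ belongs to $\Phi(\cM)$ for all $t\in[0,1]$. The value of $f$ at this matrix is $tf(\Phi)$. We have $f(\Phi)>0$, because the angles sum to zero and $\theta_r>\theta_{r+1}$. Taking $t<1$ close to $1$ gives a contradiction.
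\end{proof}

\section{Escape Step}\label{SecEscape}

Suppose that the Newton step stalls at $U$. In this section, $S_j,D_j,K,J,Q,R$ refer to the splitting $\bar U$. By \eqref{NewResidual}, the coefficient of $t^2$ in $g(\bar U(tw))^2$ is the quadratic form
$$
q(w)\Def\|Jw\|^2+2\la R,Q(w)\ra,\qquad w\in\fu^m .
$$
As is customary in non-convex optimization \cite{mccormick}, we move along a direction of negative curvature. Let $w$ be a unit eigenvector for the least eigenvalue of $q$, and set
\begin{equation}\label{Escape}
\boxed{\;U^+:=\bar U\bigl(\pm M^{-5}\sqrt{\bar g}\;w\bigr),\;}
\end{equation}
with the sign that gives the smaller residual. By \eqref{Split} and Lemma~\ref{LemQSC}, this step is defined whether or not the problem is solvable.

\begin{theorem}\label{ThEscape}
Let $I\in\Phi(\cM)$ and $0<g\le\gamma/M$, and let step \eqref{Newton} stall. Then the least eigenvalue of $q$ is at most $-2M^{-3}\bar g$. For any unit $w$ with $q(w)\le-M^{-3}\bar g$, step \eqref{Escape} gives
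$$
g(U^+)\le\bigl(1-\tfrac13M^{-13}\bigr)g\le(1-\tau)g .
$$
\end{theorem}
\begin{proof}
Take $k,\Gamma,P$ from Lemma~\ref{LemSplit}, and apply Section~\ref{SecReducible} to $\bar U$. The space $\W$ is the orthogonal sum of the subspaces $P_p\C^{n\times n}P_{p'}$ with $p\le k<p'$, and each of them is invariant under all $T_j$. The induced decomposition of $\cZ$ is orthogonal both for the inner product and for $\Omega$. By Lemmas~\ref{LemGap} and~\ref{LemNegative}, one summand contains a vector $\xi$ such that
$$
\|\xi\|_{\bar U}=1,\qquad h(\xi)\le-\tfrac1{2m+3}\le-\tfrac1M,\qquad[Y,\xi_j]=\ii\kappa\xi_j,\quad\kappa=y_p-y_{p'}\ge\Gamma .
$$
Put $v_j=D_j^{-1/2}\delta_j-(D_j^{-1/2}\delta_j)^*$ for $j\le m$. Then $v\in\fu^m$ and $\|v\|^2\le2$. The curves
$$
S_j(t)=K_j(tv)S_j\quad(j\le m),\qquad S_\ell(t)=e^{t\hat\xi_\ell}S_\ell e^{-t\hat\xi_\ell}
$$
have initial velocities $\hat\delta_jS_j=[\hat\xi_j,S_j]$, so Lemma~\ref{LemSecond} applies. Here, $\Psi(t)=K(tv)S_\ell(t)\bar\Phi$, and hence
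$$
\Phi(\bar U(tv))=\Psi(t)\cdot\bar\Phi^{-1}S_\ell(t)^{-1}\bar\Phi .
$$
The second factor has constant trace and equals $\bar\Phi$ at $t=0$. Since $\|A-I\|^2=2n-2\re\tr A$ for a unitary $A$, we obtain
$$
q(v)=-2\re\tr(\Psi_2\bar\Phi)=2\la\Psi_2,\bar G\ra .
$$

Let us bound $\Psi_2$. Multiplying the Taylor series and using $Jv=-\hat\delta_\ell$, we get
$$
\Psi_2=Q(v)-\hat\delta_\ell^{\,2}+\tfrac12\bigl[\hat\xi_\ell,[\hat\xi_\ell,S_\ell-I]\bigr]\bar\Phi .
$$
By Lemma~\ref{LemSplit}, $\Gamma/2\preceq D_\ell\preceq2$ on $\W$. Thus, $\|\hat\delta_\ell\|^2\le4$ and $\|\hat\xi_\ell\|^2\le4/\Gamma$, which gives $\|\Psi_2\|\le2M+4+8\bar g/\Gamma\le M^2$. Therefore,
$$
q(v)\le2\kappa h(\xi)+2\|\Psi_2\|\,\|\bar G-Y\|\le-2000M^{-3}g+2M^{-3}g\le-4M^{-3}\bar g .
$$
As $\|v\|^2\le2$, the first claim follows.

Now let $\|w\|=1$ and $q(w)\le-M^{-3}\bar g$. Choose the sign so that $\la R,Jw\ra\le0$, and let $t=M^{-5}\sqrt{\bar g}$. From $q(w)\le0$, we have $\|Jw\|^2\le2M\bar g$. Hence,
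\begin{align*}
\|R+tJw+t^2Q(w)\|^2&\le\bar g^2+t^2q(w)+2Mt^3\|Jw\|+M^2t^4\\
&\le\bar g^2\bigl(1-M^{-13}+2\sqrt2\,M^{-27/2}+M^{-18}\bigr)\le\bar g^2\bigl(1-0.9M^{-13}\bigr).
\end{align*}
Since $\bar g\le2\gamma/M$, the remainder in \eqref{Taylor} is at most $2M^{-13}\bar g\sqrt{2/M}\le0.09M^{-13}\bar g$. Thus, $g(U^+)\le(1-0.36M^{-13})\bar g$. It remains to use the upper bound on $\bar g$ from \eqref{Split}.
\end{proof}

Consequently, for a solvable problem, one of the two steps gives the \underline{linear rate} $1-\tau$ at every point with $g\le\gamma/M$. This rate depends only on $n+m$.

\section{Path-Following Scheme}\label{SecPath}

We now consider an arbitrary input $\alpha\in\fA^m$, with no assumption on its gaps. Let $x^\circ\in\fA$ be the point with coordinates $x_a^\circ=\frac{n+1-2a}{2n}$. We follow the segment
$$
\alpha_j(s)\Def(1-s)\alpha_j+sx^\circ,\qquad s\in[0,1].
$$
It has three useful properties.

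\begin{enumerate}
\item \textit{Explicit start.} The class $C(x^\circ)$ consists of the unitary matrices with characteristic polynomial $z^n+(-1)^n$. It is closed under inversion, and it contains every unitary weighted cyclic shift of determinant one. Let $Z\in C(x^\circ)$ be diagonal, and let $B$ be such a shift with weights $\pm1$. Then $ZB$ is again such a shift. Concatenating pairs $(Z,Z^{-1})$ and, for odd $m$, one triple $(Z,B,(ZB)^{-1})$, we obtain a solution $U^\circ$ for $s=1$. By (A), if $\alpha\in\cP$, then $\alpha(s)\in\cP$ for all $s$.

\item \textit{Gaps.} The cyclic gaps between the coordinates of $\alpha_j(s)$ are at least $s/n$. So the assumption of Section~\ref{SecNorms} holds with $\gamma=s/n$.

\item \textit{Change of the parameter.} We pass from $s$ to $s'$ by replacing the eigenvalues of each $U_j$ and keeping its eigenvectors. The coordinates of a point of $\fA$ lie in $[-1,1]$. Hence, the residual changes by at most
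\begin{equation}\label{Shift}
4\pi m\sqrt n\,|s-s'|\le\tfrac1{1000}M^2|s-s'| .
\end{equation}
\end{enumerate}

This leads to the following method.

\begin{equation}\label{Method}
\begin{array}{|l|}
\hline\\[-6pt]
\qquad\qquad\textbf{Regularized Newton Scheme for Unitary Products}\\[6pt]
\hline\\[-6pt]
\textbf{Choose }\varepsilon\in(0,1).\text{ Set }s=1\text{ and }U=U^\circ.\\[6pt]
\textbf{While }s>\varepsilon/M^2\textbf{ iterate:}\\[4pt]
\quad\text{1. Set }s:=(1-M^{-4})s\text{ and }\gamma:=s/n.\text{ Move }U\text{ to the classes }C(\alpha_j(s)).\\[4pt]
\quad\text{2. }\textbf{While }g(U)>\gamma/(4M)\textbf{ iterate:}\\[4pt]
\qquad\text{2-a. Compute }U^+\text{ by the Newton step \eqref{Newton}.}\\[4pt]
\qquad\text{2-b. If }g(U^+)>(1-\tau)g(U)\text{, recompute }U^+\text{ by the escape step \eqref{Escape}.}\\[4pt]
\qquad\text{2-c. If }g(U^+)>(1-\tau)g(U)\text{, }\textbf{return}\text{ ``infeasible''. Otherwise, set }U:=U^+.\\[6pt]
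\text{Move }U\text{ to the classes }C(\alpha_j)\text{ and }\textbf{return }U.\\[6pt]
\hline
\end{array}
\end{equation}

\begin{theorem}\label{ThMain}
For every $\alpha\in\fA^m$, method \eqref{Method} stops within the number of steps given by \eqref{Complexity}. If it returns a tuple $U$, then $U_j\in C(\alpha_j)$ and $\|U_1\cdots U_m-I\|\le\varepsilon$. If $\alpha\in\cP$, then it returns a tuple.
\end{theorem}
\begin{proof}
Before Step 1, we have $g\le s/(4nM)$. Let $s'$ be the new value of the parameter. By \eqref{Shift}, after Step 1 we have
$$
g\le\frac s{4nM}+\frac s{1000M^2}\le\frac s{2nM}\le\frac{s'}{nM}=\frac\gamma M .
$$
The inner loop only decreases $g$, so all its steps are well defined. It ends after at most $1+\tau^{-1}\ln4$ steps. The number of outer iterations is at most $1+M^4\ln(M^2/\varepsilon)$. This gives \eqref{Complexity}.

By \eqref{Shift}, the residual of a returned tuple is at most $s/(4nM)+M^2s/1000\le\varepsilon$. Finally, if $\alpha\in\cP$, then $\alpha(s)\in\cP$, and Theorem~\ref{ThEscape} shows that Step 2-c never returns ``infeasible''.
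\end{proof}

Let us pass to the bit model. We represent an iterate as $U_j=V_j\Lambda_j(s)V_j^*$. Here, $\Lambda_j(s)$ is the diagonal matrix of the prescribed eigenvalues, and $V_j$ is the polar factor of a stored, nearly unitary matrix with rational entries. Thus, the stored data define an \textit{exact} point of $\cM$.

\begin{theorem}\label{ThBits}
Let $\alpha\in\fA^m$ be rational and written in binary, with $n$ and $m$ being part of the input. There is a deterministic algorithm that decides whether $\alpha\in\cP$ in polynomial time. For $\alpha\in\cP$, it computes $U_j\in C(\alpha_j)$ with $\|U_1\cdots U_m-I\|\le\varepsilon$ in time polynomial in the input length and $\ln\frac1\varepsilon$.
\end{theorem}
\begin{proof}
First, we implement \eqref{Method} in finite precision. All values of $s$ are rationals of polynomial length. Whenever a step is performed, the numbers $\gamma,g,\beta,\Delta$ are at least $\varepsilon M^{-\cO(1)}$. One step is a composition of a bounded number of stages of the following kinds:
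\begin{itemize}
\item sums, products of unitary matrices, scalar elementary functions, and exponentials of matrices of norm at most $1$;
\item a linear system with eigenvalues in $[\beta,\beta+2m]$, and polar factors of nearly unitary matrices;
\item spectral projectors of normal matrices, for groups of eigenvalues separated by at least $\min\{\gamma/2,\Delta\}$;
\item the matrix of $q$, obtained from \eqref{Taylor} by finite differences and polarization, and an approximate minimizer of its Rayleigh quotient.
\end{itemize}
Each stage can be carried out to $b$ bits in time polynomial in $b$ and the size of its data; see \cite{pc} for the eigenvalue computations. Apart from the choices of the clusters and of $w$, the stages have Lipschitz constants polynomial in $M/\varepsilon$. These two choices tolerate errors. A gap in $[\Delta,2\Delta]$ may be cut or not, and Theorem~\ref{ThEscape} leaves a factor of two in the Rayleigh quotient.

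Hence, with $b=\cO(\ln(M/\varepsilon))$, we can store a point whose residual is within $\tau g/8$ of that of an admissible exact step. We can also evaluate the tests with error at most $\tau g/8$. Let us replace $1-\tau$ by $1-\tau/2$ in Steps 2-b and 2-c. Then:
\begin{itemize}
\item a rejected Newton step stalls in the exact sense, so Lemma~\ref{LemSplit} applies;
\item for $\alpha\in\cP$, the escape step is accepted, by Theorem~\ref{ThEscape};
\item each accepted step multiplies the true residual by at most $1-\tau/4$.
\end{itemize}
The errors do not accumulate, because our estimates hold at every point of $\cM$ with $g\le\gamma/M$. The proof of Theorem~\ref{ThMain} also has room for an approximate test in Step 2. Thus, that theorem remains valid, and the running time is polynomial.

It remains to decide feasibility exactly. Let $L$ be a common denominator of $\alpha$, and run the method with $\varepsilon=1/(nL)$. If it returns ``infeasible'', then $\alpha\notin\cP$. Suppose that it returns $U$. Then $\log\Phi(U)$ is traceless and has norm at most $\pi\varepsilon/2$. Replacing $U_m$ by $U_m\Phi(U)^{-1}$ makes the product equal to $I$, and it moves $\alpha_m$ by at most $\varepsilon/4$. So $\alpha$ violates each inequality in (A) by at most $\sqrt n\,\varepsilon/4<1/L$. Both sides of each inequality are multiples of $1/L$. Therefore, $\alpha\in\cP$.
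\end{proof}

Finally, let $\lambda_1,\dots,\lambda_m$ be dominant integral weights of $\mathfrak{sl}_n$ of level at most $k$, written as vectors with zero sum, so that $\lambda_j/k\in\fA$. The \textit{fusion coefficient} $N_k(\lambda_1,\dots,\lambda_m)$ is the dimension of the corresponding space of conformal blocks on the sphere. By the quantum saturation theorem and its relation to the eigenvalue problem \cite{aw,bel08}, this number is non-zero if and only if $\sum_j\lambda_j$ lies in the root lattice and $(\lambda_1/k,\dots,\lambda_m/k)\in\cP$. Thus, Theorem~\ref{ThBits} gives the quantum analogue of the results in \cite{dm,mns}.

\begin{corollary}\label{CorFusion}
Given $k$ and $\lambda_1,\dots,\lambda_m$ in binary, with $n$ and $m$ being part of the input, we can decide whether $N_k(\lambda_1,\dots,\lambda_m)\ne0$ in deterministic polynomial time.
\end{corollary}

\section{Discussion}

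We have shown that both the decision and the search versions of the multiplicative Horn problem are solvable in deterministic polynomial time. The rule $\beta=2Mg$, adapted from \cite{doikov}, has two roles in our method. It makes the Newton step safe without any lower bound on $H$. When the step is slow, it also forces an approximate symmetry whose error \eqref{Nu} is small \textit{relative to the residual}, so that the symmetry can be made exact at negligible cost. The analysis uses neither a convex potential nor a bound on the distance to a minimizer, and the method never computes a Gromov--Witten invariant.

Several questions remain open. First, the exponent in \eqref{Complexity} is far too large for practice. An adaptive choice of $\beta$ and of the length of the escape step may behave much better, but we have not analysed or tested it. Second, our algorithm is not strongly polynomial, and it does not show that $\cP$ is a projection of a polytope with polynomially many facets. Finally, statement (B) holds for all compact simply connected groups. It would be interesting to extend the splitting of Section~\ref{SecNewton}, and with it the whole method, to that setting.

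\end{document}
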